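# Change Point Detection in High-Dimensional Monotone Index Models without Eigenvalue or Margin Conditions

Claude

*Autonomous unpublished manuscript*

*Abstract:* Efficient change point methods for high-dimensional regression usually require a well-conditioned design and, for binary responses, a smooth link or a margin. We show that none of these is needed when the sparsity $d$ is fixed. On each segment the regression function is an unknown, possibly discontinuous, monotone function of a $d$-sparse linear index, and the $p$ covariates follow an arbitrary distribution on $B$-bit vectors. We estimate such a function to squared error $\alpha$ from $(B\log p/\alpha)^{O_d((\log\log p)^d)}$ observations. The running time is polynomial in $p$ and the sample size, with an exponent independent of $d$. In particular, halfspaces of constant sparsity with polylogarithmic bit length are learnable under every distribution, without a margin, from $p^{o(1)}$ examples in fixed polynomial time. A three-step procedure built on this estimator finds the number of change points and locates each at the optimal rate. The main tool is a decomposition theorem for sparse combinations of the columns of an arbitrary matrix.

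## 1 Introduction

Data collected over a long period are seldom described by a single regression function. The offline change point problem asks for the number of changes, their locations, and the regression function between them. Bai and Safikhani (2022) answer these questions for a broad family of sparse linear models with one efficient procedure, under restricted eigenvalue conditions. They name nonlinear models as an open direction.

A general nonlinear theory faces two obstacles. The first is collinearity. The index $\beta'x$ may be far smaller than the covariates that form it, so that the response is almost uncorrelated with each of them. The second has no linear counterpart. A bounded response conceals the magnitude of the index, and a few extreme observations can determine every second moment while carrying almost no information. Searching over all supports avoids both problems, but takes time of order $p^d$. Ignoring sparsity requires segments of length of order $p$.

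We overcome both obstacles for every fixed $d$. From the design alone, we compute a list of $O_d(p^2)$ low-dimensional subspaces. After a few rows are deleted, any given sparse index vector is, up to a negligible error, a sum of fewer than $2^{d+1}$ vectors from these subspaces. These vectors are nearly orthogonal, which excludes cancellation. They are also spread over many coordinates, which makes one of them visible through the signs of the index. This gives a test for dependence, then an estimator, and finally a change point procedure.

The contributions are (a) an estimator for sparse monotone index models under arbitrary covariate distributions, with subpolynomial sample size and fixed polynomial running time; (b) recovery of the number of change points, and optimal localization, in the same generality; and (c) the decomposition behind both. These are results about what polynomial-time algorithms can do. The constants are large, and we do not propose the procedure for practical use.

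### 1.1 Related Works

For sparse linear regression with well-conditioned designs, sharp localization rates were obtained by Rinaldo et al. (2021) and Xu et al. (2024). Cho and Li (2025) avoid model fitting by scanning marginal covariances. For generalized linear models, Wang et al. (2023) use $\ell_1$-penalized likelihood, and Arpino and Venkataramanan (2026) study Gaussian designs with sample size proportional to $p$.

The computational difficulty is present without any change point. Winnow (Littlestone, 1988) learns a sparse halfspace with a number of mistakes polynomial in the inverse margin, which can be exponential in $B$. The single-index algorithms of Kalai (2004) and Kakade et al. (2011) depend polynomially on a Lipschitz constant and a norm of $\beta$. Linear programming needs no margin but uses order $p$ examples (Blumer et al., 1989).

For linear regression with arbitrary covariance, Kelner et al. (2023) raised the problem of using $f(d)p^{1-c}$ observations without exhaustive search. They solved it when the covariance is known and has few outlying eigenvalues. Chandrasekaran et al. (2025) allow arbitrary designs when the support is random. We know of no earlier algorithm for sparse halfspaces or sparse logistic regression that has the guarantees below for every distribution and every support. Our estimator is not itself sparse, so hardness results for finding sparse solutions (Gupte and Vaikuntanathan, 2021) do not apply.

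Several ingredients are borrowed. Adapting a dictionary to the design follows Kelner et al. (2023). Deleting rows of high leverage comes from Blum et al. (1998) and Dunagan and Vempala (2004). Lemma 1 adapts the random walk argument of Arora et al. (2015). The passage from testing to weak prediction is due to Vadhan (2017) and Kothari and Livni (2018), and the boosting step follows Kalai (2004). The three-step scheme of Section 3 is modelled on Bai and Safikhani (2022). We prove each of these steps in the form needed.

Section 2 gives the model, Section 3 the procedure, Section 4 the results and Section 5 examples. Section 6 concludes. Subroutines and proofs are in the appendices.

**Notation:** We write $[p]=\{1,\dots,p\}$. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector, the operator norm of a matrix, or the $L^2$ norm of a function. $P_W$ is the orthogonal projection onto $W$, and $v1_\Omega$ is $v$ with its coordinates outside $\Omega$ set to zero. The constants $C$, $C_d$ and $C_k$ depend only on their subscripts and may change from line to line. Running times count operations on real numbers, with a singular value decomposition charged at cubic cost. We assume $p\ge3$ and $B\ge1$.

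## 2 Model Formulation

Let $\mathcal X=\{x\in\mathbb Z^p:\|x\|_\infty\le2^B\}$. Let $\mathcal F_d$ be the class of functions $f(x)=\sigma(\beta'x)$, where $\beta\in\mathbb R^p$ has at most $d$ nonzero entries and $\sigma:\mathbb R\to[0,1]$ is nondecreasing. There is no other restriction on $\beta$ or $\sigma$.

We observe independent pairs $(x_t,y_t)\in\mathcal X\times[0,1]$ for $t\in[n]$. There are change points $1=t_0<t_1<\dots<t_{m_0+1}=n+1$ such that
$$
\mathbb E[y_t\mid x_t]=f_j(x_t),\qquad t_{j-1}\le t<t_j .
$$
The link, the support and the coefficients may all change. The jump sizes are $\nu_j=\|f_{j+1}-f_j\|$, measured under the covariate distribution. The minimum spacing is $\Delta_n=\min_{0\le j\le m_0}(t_{j+1}-t_j)$.

## 3 Proposed Algorithm

The inputs are $d$, $B$, a lower bound $\nu\in(0,1]$ on the jumps, and an error probability $\delta\in(0,1/2)$.

**(Step I) Block Fitting.** Form consecutive blocks $\mathcal B_1,\dots,\mathcal B_{\lfloor n/b_n\rfloor}$ of length $b_n$. On block $i$ compute the estimator $\hat f_i$ of Appendix A.4, with accuracy $\nu^2/400$ and error probability $\delta/(4n)$.

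**(Step II) Hard-thresholding.** Flag an interior block $i$ if
$$
\frac1{b_n}\sum_{t\in\mathcal B_i}\big(\hat f_{i+1}(x_t)-\hat f_{i-1}(x_t)\big)^2\ge\frac{\nu^2}{4}. \tag{3.1}
$$
Let $\hat m$ be the number of maximal runs of consecutive flagged blocks.

**(Step III) Exhaustive Search.** Suppose the $j$th run begins at block $i$. Let $\hat t_j$ minimize
$$
\sum_{t<s}\big(y_t-\hat f_{i-1}(x_t)\big)^2+\sum_{t\ge s}\big(y_t-\hat f_{i+2}(x_t)\big)^2,
$$
where both $s$ and $t$ range over $\mathcal B_i\cup\mathcal B_{i+1}$. Estimate $f_{j+1}$ by $\tilde f_{j+1}=\hat f_{i+2}$, and estimate $f_1$ by $\tilde f_1=\hat f_1$. If a required block does not exist, report failure.

## 4 Theoretical Properties

For $\alpha\in(0,1/2]$ put
$$
H_0=\frac{B\log p}{\alpha},\qquad
N(\alpha)=H_0^{\,C_d\,[\log(2+\log p/\log H_0)]^{d}},
$$
with $C_d$ sufficiently large. As $p\to\infty$, this is at most $(B\log p/\alpha)^{O_d((\log\log p)^d)}$. Since $[\log(2+z)]^d=o(z)$, for each $\eta>0$ it is also at most $p^\eta H_0^{C(d,\eta)}$. In particular, $N(\alpha)=p^{o(1)}$ whenever $B/\alpha=p^{o(1)}$.

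The first theorem is the main result.

**Theorem 1.** *Let $(x,y)$ have any distribution on $\mathcal X\times[0,1]$ whose regression function $f$ lies in $\mathcal F_d$. From $N'=\lceil N(\alpha)\log(2/\delta)\rceil$ independent observations, a randomized algorithm returns $\hat f:\mathcal X\to[0,1]$ such that*
$$
\mathbb P\big(\|\hat f-f\|^2\le\alpha\big)\ge1-\delta .
$$
*Computing $\hat f$, or evaluating it at a point, takes $(pN')^{C}$ operations, where $C$ is an absolute constant.*

For change point detection we use the following assumptions.

- **(A1.)** The $x_t$ have a common distribution on $\mathcal X$.
- **(A2.)** Every $f_j$ belongs to $\mathcal F_d$, and every $\nu_j$ is at least $\nu$.
- **(A3.)** The block length is $b_n=\lceil N(\nu^2/400)\log(8n/\delta)\rceil$, and $\Delta_n\ge5b_n$.

The covariance may be singular, and there is no moment equivalence, anti-concentration or margin condition.

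**Theorem 2.** *Suppose A1–A3 hold. The procedure of Section 3 takes $n(pb_n)^C$ operations. With probability at least $1-\delta$, we have $\hat m=m_0$ and, for all $j$,*
$$
|\hat t_j-t_j|\le\frac{25\log(8m_0/\delta)}{\nu_j^2},\qquad \|\tilde f_j-f_j\|\le\frac{\nu}{20}.
$$

The localization error does not involve $p$, $d$ or $B$. Its order $\nu_j^{-2}$ is optimal. Indeed, for a Bernoulli mean that moves from $1/2$ to $1/2+\nu$ with $\nu\le1/4$, two locations at distance $c/\nu^2$ give laws with Kullback–Leibler divergence $O(c)$.

Both theorems rest on the following statement about arbitrary matrices.

**Theorem 3.** *Let $X\in\mathbb Z^{q\times p}$ have entries bounded by $2^B$ in absolute value, and let $H\ge C_k(B+\log q+\log p)$ be an integer. There are a number*
$$
D_k\le H^{C_k[\log(2+\log p/\log H)]^{k-1}},
$$
*depending only on $k$, $p$ and $H$, and a randomized algorithm with the following property. Given $X$, it outputs a family $\mathcal W$ of at most $C_kp^2$ nonzero subspaces of $\mathbb R^q$ in $(pqD_k)^C$ operations.*

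*Fix a $k$-sparse $w\in\mathbb Z^p$ with $\|w\|_\infty\le2^B$, and put $\theta=Xw$. With probability at least $0.99$ there is a set $\Omega\subset[q]$, with $|\Omega|\le2^kD_k$, such that every $\xi\in[-1,1]^q$ satisfying*
$$
\sum_{t\notin\Omega}\xi_t\theta_t\ \ge\ H^{-3}\sum_{t\notin\Omega}|\theta_t|\ >\ 0 \tag{4.1}
$$
*has $\|P_W\xi\|^2\ge H^2\dim W$ for some $W\in\mathcal W$.*

Condition (4.1) holds for $\xi=\operatorname{sign}(\theta)$ whenever $\theta$ does not vanish outside $\Omega$, however uneven its entries are. By contrast, a vector of independent random signs has $\|P_W\xi\|^2\le C_k\log(pq)\dim W$ throughout $\mathcal W$ with high probability.

## 5 Examples of Models

### 5.1 Threshold Model

Let $y=1\{\beta'x\ge c\}$. The classifier $1\{\hat f\ge1/2\}$ then errs with probability at most $4\alpha$. Thus Theorem 1 gives a distribution-free learner for sparse halfspaces. If labels are flipped independently with probability $\eta<1/2$, the model remains in $\mathcal F_d$, and the classifier disagrees with the halfspace with probability at most $\alpha/(1/2-\eta)^2$.

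### 5.2 Generalized Linear Model

Logistic and probit regression belong to $\mathcal F_d$, with no bound on the coefficients. Real covariates can be handled by rounding. Suppose $\|x\|_\infty$, $\|\beta\|_1$ and the Lipschitz constant of $\sigma$ are at most $\Lambda\ge1$. Rounding to a grid of width $\Lambda2^{-B}$ changes $f$ by at most $\Lambda^32^{-B}$. A rounded sample of $N'$ binary observations is therefore within total variation distance $N'\Lambda^32^{-B}$ of a sample from the exact model. Hence $B=\lceil C_d\log(\Lambda p/(\alpha\delta))\rceil$ suffices, and $\Lambda$ enters the sample size only through its logarithm.

### 5.3 Transformation Model

Let $z=G(\beta'x+e)$, where $G$ is nondecreasing and $e$ is independent of $x$ with an arbitrary law. Every nondecreasing $[0,1]$-valued function of $z$ has its regression function in $\mathcal F_d$. This covers linear regression with heavy-tailed errors and the uncensored proportional hazards model.

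## 6 Concluding Remarks

For fixed sparsity, monotonicity of the link is enough for efficient estimation and change point detection from subpolynomially many observations. Some restriction on the link appears necessary. A noisy parity of $d$ bits is a non-monotone index model, and the best known algorithms for it take time $p^{\Omega(d)}$ (Valiant, 2015).

Several questions remain open. Our sample size exceeds the order $\log p$ attained by exhaustive search, and the dependence of A3 on $\nu$ and $d$ is far from the statistical limit. We also do not treat serially dependent covariates or remove the dependence on $B$.

## Appendix A: Details about Algorithms

Sections A.1–A.3 describe the algorithm of Theorem 3. Section A.4 describes the estimator of Theorem 1.

### A.1 Parameters and labellings

Put
$$
\varepsilon=\frac1{8k2^k},\quad \tau=\Big\lceil\frac1\varepsilon\log\Big(2+\frac{\log p}{\log H}\Big)\Big\rceil,\quad D_1=H^{100/\varepsilon},\quad D_{r+1}=D_r^{5000\tau}.
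$$
Let $a_r=D_r^{1/100}$, let $R_r=D_r^{23\tau}$ for $r<k$, and let $R_k=1$. We use freely that $H$ exceeds any prescribed function of $k$. Since $\log p\le H$, we have $\log D_k=O_k((\log H)^k)$, and so
$$
D_k^{4k}\le e^{H/10}. \tag{A.1}
$$

A *type* is a nonempty subset of $[k]$, and its *level* is its size. A pair $(i,j)\in[k]\times[p]$ represents column $j$ as a candidate for position $i$ of the support. A *labelling* gives a string $\ell_K(i,j)$ for every type $K$, every $i\in K$ and every $j\in[p]$. We always have $\ell_{\{i\}}(i,j)=j$.

For $i\in I$ define the *node*
$$
u_I(i,j)=\big(I,(\ell_K(i,j))_{K\supseteq I}\big).
$$
It has type $I$ and level $|I|$. Different pairs can give the same node. For each $K\supsetneq I$, this node determines $u_K(i,j)$, which we call its *ancestor* of type $K$. There are at most $k2^kp$ nodes. Informally, a node of type $I$ stores directions shared by the columns in positions $I$.

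For a node $c$ of type $K$ and for $i\in K$, let $L_i(c)=\{j:u_K(i,j)=c\}$. If this set is nonempty and $i\in I\subsetneq K$, let $\mu_{c,I,i}$ be the law of $u_I(i,j)$ for $j$ uniform on $L_i(c)$. Its atoms have mass at least $1/p$.

A labelling is *consistent* with $(j_1,\dots,j_k)$ if, for every $K$, the string $\ell_K(i,j_i)$ is the same for all $i\in K$. In that case $u_I^\star=u_I(i,j_i)$ does not depend on the choice of $i\in I$.

### A.2 The sweep

Fix a labelling. Each node $u$ holds a subspace $W_u\subset\mathbb R^q$ and a set of rows $S_u\subset[q]$. Write $E_u=\operatorname{span}\{e_t:t\in S_u\}$. Initially $W_u$ is the span of the column $X_j$ when $u=u_{\{i\}}(i,j)$. All other subspaces are zero and all sets are empty.

While level $r$ is being processed, each node $u$ of that level also holds a matrix $G_u$ with column space $W_u$. To *reduce $u$ by a subspace $Z$*, replace $G_u$ by $G_u-P_ZG_u$, set its singular values below $e^{-H}$ to zero, and update $W_u$.

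**Clean$(u)$**, for $u$ of level $r$. Apply the following rules until neither applies.

1. Let $Z$ be $E_u$, or $W_c$ or $E_c$ for an ancestor $c$. If $\|P_ZP_{W_u}\|>1/D_k$, reduce $u$ by $Z$.
2. If $\|P_{W_u}e_t\|^2>D_r^{-1/2}$ for a row $t$, insert $t$ into $S_u$ and reduce $u$ by the span of $e_t$.

**Share$(r)$.**

1. For every measure $\mu=\mu_{c,I,i}$ with $|I|=r$, compute a top unit eigenvector $z$ of $\mathbb E_{u\sim\mu}P_{W_u}$ and a row $t$ maximizing $\mu\{u:t\in S_u\}$. Add $z$ to $W_c$ and $t$ to $S_c$.
2. Reduce each level-$r$ node $u$ by the span of one of the vectors just added to its ancestors, chosen to maximize $\|P_{W_u}z\|$. Remove from $S_u$ the rows just added to its ancestors.

**Sweep$(r)$.** For each level-$r$ node, let the columns of $G_u$ be an orthonormal basis of $W_u$. Draw $R$ uniformly from $[R_r]$ and perform $R$ rounds. Each round consists of the following steps.

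1. If $r<k$, call Sweep$(r+1)$.
2. Clean every level-$r$ node.
3. Unless this is the last round, run Share$(r)$.

The *final state* is the state after one call of Sweep$(1)$.

### A.3 The search tree

Each vertex of the tree carries a labelling. At the root, $\ell_K$ is empty whenever $|K|\ge2$. At each vertex we compute the final state afresh, with new randomness, and put every nonzero $W_u$ into $\mathcal W$.

The children are defined as follows. Take incomparable types $I,J$ with $|I|\ge|J|$, put $K=I\cup J$, and fix $i\in I$ and $i'\in J\setminus I$. Choose either $W$ or $E$ for the nodes of type $I$, and either $W$ or $E$ for those of type $J$. For each node $c$ of type $K$, apply Lemma 1 to these subspaces with $\mu=\mu_{c,I,i}$, $\mu'=\mu_{c,J,i'}$ and $D=D_{|I|}$, provided its hypotheses hold.

There is one child for each such choice and each pair of integers $g\ge\lfloor\log D_1\rfloor$ and $1\le l\le e^{6\varepsilon g}$. To form its labelling:

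1. For each $c$, number the rectangles in the $l$th batch of gain $g$, if that batch exists.
2. Give each node of type $I$ or $J$ the number of its rectangle, or $0$ if it has none.
3. Append to $\ell_K(a,j)$ the number of $u_I(a,j)$ if $a\in I$, and the number of $u_J(a,j)$ if $a\in J\setminus I$.

A vertex is kept only if the gains along its path sum to at most $\Gamma=k2^k\log p$.

### A.4 The estimator

First replace each response $y$ by a Bernoulli variable with mean $y$. Put $k=d+1$, $H=\lceil C_dB\log p/\alpha\rceil$ and $q=D_k^2$, where $D_k$ is computed for $p+1$ columns.

**Test.** Given $q$ observations, append a column of ones to the design and compute $\mathcal W$. Set $\psi=1$ if
$$
\|P_W(y-\bar y\mathbf 1)\|\ge\tfrac12H\sqrt{\dim W}\quad\text{for some }W\in\mathcal W,
$$
and set $\psi=0$ otherwise.

**Weak predictor.** Given $2q$ observations, draw $s$ uniformly from $[q]$ and fix the randomness of the test. Form the sample whose $t$th pair is $(x_t,y_t)$ for $t<s$ and $(x_t,y_{q+t})$ for $t>s$. Let $h(x)$ be the value of $\psi$ with $s$th pair $(x,1)$, minus its value with $s$th pair $(x,0)$.

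**Boosting.** Start from $\hat f=0$ and repeat the following $q^3$ times.

1. Draw $q^7$ new observations. On each level set $A$ of $\hat f$ that contains at least $2q$ of them, build a weak predictor $h_A$ from the first $2q$. On the other level sets put $h_A=0$.
2. Split each $A$ according to the value of $h_A$.
3. Using $q^7$ further observations, replace $\hat f$ on each part by the average response there, rounded to a multiple of $q^{-2}$. Use $0$ on parts with no observations.

Finally, run the boosting algorithm $\lceil\log_2(2/\delta)\rceil$ times. Keep the fit with the least squared error on $C\alpha^{-2}\log(2/\delta)$ new observations. To obtain accuracy $\alpha$, the whole construction is run with $\alpha/7$ in place of $\alpha$.

## Appendix B: Technical Lemmas

Let $A$ and $A'$ be disjoint finite sets with probability measures $\mu$ and $\mu'$, whose atoms all have mass at least $1/p$. A rectangle $U\times U'\subset A\times A'$ has *gain* $g$ if $\min\{\mu(U),\mu'(U')\}\le e^{-g}$. A *batch of gain $g$* is a collection of vertex-disjoint rectangles of gain $g$.

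**Lemma 1.** *Let $D\ge D_1$. Suppose each $u\in A\cup A'$ has an orthogonal projection $P_u$ on $\mathbb R^q$ of rank at most $D$, and that $\|\mathbb E_\mu P_u\|\le D^{-21\tau}$. Join $u\in A$ to $v\in A'$ if $\|P_uP_v\|>1/D$. In $(pq\tau)^C$ operations one can cover all edges by batches with integer gains $g\in[\lfloor\log D\rfloor,\log p]$, using at most $e^{6\varepsilon g}$ batches of each gain $g$.*

*Proof.* We first prove the following claim.

> Every nonempty set $\mathcal E$ of edges admits a rectangle, formed from vertices that are not isolated in $\mathcal E$, which has a gain $g$ in the stated range and contains at least a fraction $e^{-5\varepsilon g}$ of the edges of $\mathcal E$ that touch it.

Let $\pi$ be uniform on $\mathcal E$. Call a vertex *heavy* if its marginal mass under $\pi$ exceeds $D$ times its mass under $\mu$ or $\mu'$. The heavy vertices on either side have measure below $1/D$. If those on one side meet a quarter of the edges, take them together with all non-isolated vertices of the other side. This proves the claim with $g=\lfloor\log D\rfloor$.

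Otherwise, let $\omega$ be the restriction of $\pi/D$ to the edges with no heavy endpoint. Its total mass is at least $1/(2D)$, and its marginals are at most $\mu$ and $\mu'$. Define $T:L^2(\mu)\to L^2(\mu')$ by
$$
(Th)(v)=\frac1{\mu'(v)}\sum_u\omega(u,v)h(u),
$$
and put $M=T^*T$. Both $T$ and $T^*$ preserve nonnegativity and contract $L^1$ and $L^2$. Let $\delta_u=1_{\{u\}}/\mu(u)$ and $\kappa_s=\max_u\|M^s\delta_u\|^2$. The sequence $\kappa_s$ is nonincreasing, and $\kappa_0\le p$.

*A lower bound on $\kappa_\tau$.* Regard $P=(P_u)_{u\in A}$ and $P'=(P_v)_{v\in A'}$ as functions with values in the space of matrices under the trace inner product. Their squared norms are at most $D$. On edges we have $\operatorname{tr}(P_uP_v)\ge D^{-2}$. Hence $\langle TP,P'\rangle\ge D^{-3}/2$, and so $\langle P,MP\rangle\ge D^{-7}/4$. Jensen's inequality for the spectral measure of $M$ gives $\langle P,M^{2\tau}P\rangle\ge D^{-18\tau}$.

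The kernel $\langle M^\tau\delta_u,M^\tau\delta_{u'}\rangle$ of $M^{2\tau}$ is at most $\kappa_\tau$, and $\operatorname{tr}(P_uP_{u'})\ge0$. Therefore
$$
D^{-18\tau}\le\kappa_\tau\operatorname{tr}\big[(\mathbb E_\mu P_u)^2\big]\le\kappa_\tau D^{1-21\tau},
$$
which gives $\kappa_\tau\ge D^2$.

*A step with little decay.* There is an $s<\tau$ with $\kappa_{s+1}\ge\kappa_s^{1-\varepsilon}$. Otherwise $\log\kappa_\tau\le e^{-\varepsilon\tau}\log p<\log H$, a contradiction. Put $\kappa=\kappa_s\in[D^2,p]$, and choose $u_0$ attaining $\kappa_{s+1}$. Let $h=M^s\delta_{u_0}$ and $h'=Th$. Both functions are nonnegative, with $L^1$ norm at most $1$ and squared $L^2$ norm at most $\kappa$. Moreover,
$$
\sum\omega(u,v)h(u)h'(v)=\|h'\|^2\ge\|Mh\|^2\ge\kappa^{1-\varepsilon}.
$$
Since $\sum\omega\max(h,h')^2\le2\kappa$, the Cauchy–Schwarz inequality gives $\sum\omega\min(h,h')^2\ge\kappa^{1-2\varepsilon}/2$.

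*Level sets.* Let $U_z=\{h^2>z\}$ and $U'_z=\{h'^2>z\}$. Using $\min(h^2,\kappa)\le\sqrt\kappa\,h$, we obtain
$$
\int_\kappa^\infty\omega(U_z\times U'_z)\,dz\ge\frac{\kappa^{1-2\varepsilon}}2-\sqrt\kappa\ge\frac{\kappa^{1-2\varepsilon}}4,
\qquad
\int_\kappa^\infty\big(\mu(U_z)+\mu'(U'_z)\big)\,dz\le2\kappa .
$$
Thus some $z\ge\kappa$ satisfies
$$
\omega(U_z\times U'_z)\ge\tfrac18\kappa^{-2\varepsilon}\big(\mu(U_z)+\mu'(U'_z)\big)>0 .
$$
These sets contain no heavy or isolated vertex. The edges touching them have $\pi$-mass at most $D(\mu(U_z)+\mu'(U'_z))$, and the edges inside have mass $D\,\omega(U_z\times U'_z)$. By Markov's inequality, $\mu(U_z)\le\kappa^{-1/2}$. The claim follows with $g=\lfloor\frac12\log\kappa\rfloor$, because $\kappa^{-2\varepsilon}/8\ge e^{-5\varepsilon g}$.

*Covering.* Starting from the uncovered edges, repeatedly take a rectangle from the claim and set aside all edges touching it, until none remain. The rectangles obtained are vertex-disjoint. For some $g$, those of gain $g$ account for at least a fraction $1/\log p$ of the edges set aside. Record them as a batch, and begin again with the edges that no recorded batch covers.

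A batch of gain $g$ covers at least a fraction $e^{-5\varepsilon g}/\log p$ of the remaining edges, and initially there are at most $p^2$ edges. The number of batches of gain $g$ is thus at most $1+2e^{5\varepsilon g}\log^2p$. This is at most $e^{6\varepsilon g}$, since $e^{\varepsilon g}\ge H^{99}$. Each rectangle is found from $O(\tau)$ matrix products and a scan of thresholds. ∎

**Lemma 2.** *The sweep takes $(pqD_k)^C$ operations. Its final state has the following properties.*

*(a) If $u$ has level $r$, then $\dim W_u\le a_r$ and $|S_u|\le D_r$.*

*(b) If $u$ has level $r$, then $\|v\|_\infty\le D_r^{-1/4}\|v\|$ for all $v\in W_u$. Also, $\|P_ZP_{W_u}\|\le1/D_k$ when $Z$ is $E_u$, or $W_c$ or $E_c$ for an ancestor $c$.*

*(c) For every $(i,j)$, the column $X_j$ is within distance $D_k^{4k}e^{-H}\|X_j\|$ of $\sum_{I\ni i}(W_{u_I(i,j)}+E_{u_I(i,j)})$.*

*Proof.* During a call of Sweep$(r)$, define
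$$
\varphi(u)=\sum_\lambda(H+1+\log\lambda),
$$
where the sum is over the nonzero singular values of $G_u$. Each term lies in $[1,H+1]$. A reduction by $Z$ increases no singular value, and before truncation it multiplies their product by at most $(1-\|P_ZP_{W_u}\|^2)^{1/2}$. If a singular value is lost, $\varphi(u)$ falls by at least $1$. In either case,
$$
\varphi(u)\text{ falls by at least }\tfrac12\|P_ZP_{W_u}\|^2. \tag{B.1}
$$

For $r<k$, the total number of rounds at level $r$ is at most $R_1\cdots R_r\le R_r^2$. Hence a node of level $r+1$ receives at most $k^22^kR_r^2\le a_{r+1}$ vectors from Share, and at most as many rows. Likewise, Sweep$(r)$ is called at most $a_r$ times. By (B.1), the number of insertions into $S_u$ over the whole computation is at most
$$
a_r+2a_r^2(H+1)D_r^{1/2}\le D_r. \tag{B.2}
$$
This proves (a). Similarly, each node undergoes at most $a_r(2a_r(H+1)D_k^2+R_r)\le D_k^3$ reductions, which gives the running time. Part (b) holds because neither $u$ nor its ancestors change after the last cleaning of $u$.

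For (c), we maintain a representation
$$
X_j=\sum_uv_u+\zeta+\rho .
$$
The sum is over the nodes $u_I(i,j)$, each $v_u$ lies in $W_u$, and $\zeta$ is supported on the union of their sets $S_u$. This union never shrinks. Initially the level-one term is $X_j$ and all other terms are zero.

At the start of a call at the level of $u$, write $v_u=G_u\gamma$ with $\|\gamma\|=\|v_u\|$. Keep $\gamma$ fixed throughout that call. When $u$ is reduced by $Z$, move $P_Zv_u$ to the corresponding ancestor or to $\zeta$. Move the truncated part, whose norm is at most $e^{-H}\|\gamma\|$, to $\rho$.

A reduction of $u$ does not increase $\|v_u\|$. The vector $v_u$ receives contributions only from lower levels, and only between calls at its own level. These nodes undergo at most $Q=D_k^4$ reductions in all. By induction on the level, $\|v_u\|\le Q^{r-1}\|X_j\|$ at level $r$ at all times. Hence $\|\rho\|\le Q^ke^{-H}\|X_j\|$. ∎

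**Lemma 3.** *Fix a labelling consistent with $(j_1,\dots,j_k)$. With probability at least $1-H^{-2}$, the final state satisfies*
$$
\|\mathbb E_\mu P_{W_u}\|\le D_{|I|}^{-21\tau}\quad\text{and}\quad\|\mathbb E_\mu P_{E_u}\|\le D_{|I|}^{-21\tau}
$$
*for all $i\in I\subsetneq K$, where $\mu=\mu_{u_K^\star,I,i}$.*

*Proof.* Fix $i$, $I$ and $K$, and put $r=|I|$. Whether a call of Sweep$(r)$ is the last one is determined before it starts, and level-$r$ nodes do not change after the last call. Condition on the history before this call. Couple it with a run of $R_r$ complete rounds, so that it stops after the cleaning step of an independent, uniformly chosen round.

By (B.1), each Share step lowers $\mathbb E_\mu\varphi(u)$ by at least $\frac12\|\mathbb E_\mu P_{W_u}\|$. The sum of these norms over the $R_r$ rounds is thus at most $2a_r(H+1)\le D_r$.

Next, $\|\mathbb E_\mu P_{E_u}\|=\max_t\mu\{u:t\in S_u\}$, and each Share step lowers $\mathbb E_\mu|S_u|$ by at least this amount. By (B.2), these norms also sum to at most $D_r$.

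At a uniformly chosen round, each norm therefore exceeds $D_r^{-21\tau}$ with probability at most $D_r^{1+21\tau}/R_r\le1/D_1$. A union bound over at most $2k4^k$ norms completes the proof. ∎

**Lemma 4.** *The search tree has at most $2p$ vertices. Fix $(j_1,\dots,j_k)$. With probability at least $0.99$, some vertex has a consistent labelling and a final state in which*
$$
\|P_ZP_{Z'}\|\le1/D_{\max(|I|,|J|)} \tag{B.3}
$$
*for all incomparable $I,J$, all $Z\in\{W_{u_I^\star},E_{u_I^\star}\}$ and all $Z'\in\{W_{u_J^\star},E_{u_J^\star}\}$.*

*Proof.* A vertex has at most $4^{k+1}e^{6\varepsilon g}\le e^{7\varepsilon g}$ children of gain $g$. Give a vertex whose path has total gain $G$ the weight $e^{-8\varepsilon G}$. Since $\sum_{g\ge\lfloor\log D_1\rfloor}e^{-\varepsilon g}\le1/2$, its children have at most half its weight in total. The whole tree therefore has weight at most $2$. Each vertex has weight at least $e^{-8\varepsilon\Gamma}=1/p$, which proves the first assertion.

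For a consistent labelling put
$$
\Phi=\sum_K\sum_{i\in K}\log|L_i(u_K^\star)|\in[0,\Gamma].
$$
The root is consistent. Consider a consistent vertex at which the conclusion of Lemma 3 holds but (B.3) fails, say for $|I|\ge|J|$. Lemma 1 applies at $c=u^\star_{I\cup J}$, and $(u_I^\star,u_J^\star)$ is an edge. It thus lies in a rectangle of some batch, of gain $g$ say.

In the corresponding child, every pair $(a,j_a)$ with $a\in I\cup J$ receives the same new symbol. Hence the child is consistent. Appending symbols can only shrink the sets in $\Phi$. By the definition of gain, the set for $i$ or for $i'$ at type $I\cup J$ shrinks by a factor of at least $e^g$. Thus $\Phi$ falls by at least $g$.

Following these children from the root gives a path of total gain at most $\Gamma$. All its vertices are kept, and there are at most $\Gamma+1$ of them. The path ends when (B.3) holds or when the conclusion of Lemma 3 fails. Each vertex uses new randomness, so the latter has probability at most $(\Gamma+1)H^{-2}\le0.01$. ∎

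The next lemma uses Theorem 3, whose proof in Appendix C depends only on Lemmas 1–4.

**Lemma 5.** *Let $(x,y)\in\mathcal X\times\{0,1\}$ have regression function $f\in\mathcal F_d$. If $f$ is constant, then $\mathbb P(\psi=1)\le1/4$. If $\operatorname{Var}f(x)\ge\alpha$, then $\mathbb P(\psi=1)\ge3/4$, and the weak predictor satisfies*
$$
\mathbb E_h\operatorname{Cov}(h(x),f(x))\ge\frac1{2q}.
$$

*Proof.* Put $\bar f=\mathbb Ef(x)$, $\xi_t=f(x_t)-\bar f$ and $\zeta_t=y_t-f(x_t)$. Then
$$
y-\bar y\mathbf 1=\xi+\zeta-(\bar y-\bar f)\mathbf 1 .
$$
Condition on the design and on $\mathcal W$, and choose an orthonormal basis of each subspace. There are at most $e^H$ basis vectors. By Hoeffding's inequality, each has absolute inner product with $\zeta$ above $H/4$ with probability at most $2e^{-H^2/8}$. Unconditionally, $\mathbb E\|(\bar y-\bar f)\mathbf 1\|^2\le1/4$. Thus, with probability at least $0.99$,
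$$
\big|\,\|P_W(y-\bar y\mathbf 1)\|-\|P_W\xi\|\,\big|\le\tfrac38H\sqrt{\dim W}\quad\text{for all }W\in\mathcal W. \tag{B.4}
$$
If $f$ is constant, then $\xi=0$, and the first assertion follows.

Now suppose $\operatorname{Var}f(x)\ge\alpha$. Consider the vectors $w$, supported on the support of $\beta$, such that $w'(x-\tilde x)\ge1$ whenever $x,\tilde x\in\mathcal X$ and $f(x)>f(\tilde x)$. This polyhedron contains a multiple of $\beta$. Apply Cramer's rule to a basic solution and clear the denominator. This gives an integer point $w$ of the polyhedron with $\|w\|_\infty\le d!\,2^{(B+1)d}$.

Put $c=\max\{w'x:x\in\mathcal X,\ f(x)\le\bar f\}$ and $\theta_t=2w'x_t-2c-1$. Then $\theta_t\ge1$ when $\xi_t>0$, and $\theta_t\le-1$ otherwise. Moreover, $\xi_t>\xi_s$ implies $\theta_t>\theta_s$. The vector $\theta$ is a $k$-sparse integer combination of the augmented columns, with coefficients of $O_d(B)$ bits. Since $\log q=O_d((\log H)^k)$, Theorem 3 applies when the constant in $H$ is large. Its exceptional set has $|\Omega|\le2^kD_k\le\alpha q/16$.

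We have $\mathbb E(\xi_t)_+=\mathbb E(\xi_t)_-\ge\alpha/2$. So each of the events $\xi_t\ge\alpha/4$ and $\xi_t\le-\alpha/4$ has probability at least $\alpha/4$. With probability at least $0.99$, each occurs at least $\alpha q/8$ times, and hence at least $\alpha q/16$ times outside $\Omega$. Among rows on which $\theta$ has a given sign, these rows have the largest values of $|\theta_t|$. Consequently
$$
\sum_{t\notin\Omega}\xi_t\theta_t\ge\frac\alpha4\cdot\frac\alpha{16}\sum_{t\notin\Omega}|\theta_t|,
$$
which implies (4.1). Theorem 3 and (B.4) now give $\mathbb P(\psi=1)\ge3/4$.

Finally, let $\pi_s$ be the probability that $\psi=1$ when the first $s$ labels are genuine and the others are replaced by independent copies. We have shown that $\pi_q-\pi_0\ge1/2$. By the definition of $h$,
$$
\pi_s-\pi_{s-1}=\mathbb E\big[\operatorname{Cov}(h(x),f(x))\mid s\big].
$$
Averaging over $s$ proves the last assertion. ∎

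## Appendix C: Proof of Main Results

**Proof of Theorem 3.** The bounds on size and running time follow from Lemmas 1, 2 and 4.

Write $\theta$ as an integer combination of columns $X_{j_1},\dots,X_{j_k}$, adding zero coefficients if necessary. Take the vertex given by Lemma 4. Write $W_I$, $S_I$ and $E_I$ for the objects at $u_I^\star$, and put $D_I=D_{|I|}$. Let $\Omega=\bigcup_IS_I$, so that $|\Omega|\le2^kD_k$. By Lemma 2(c) and (A.1),
$$
\theta=\sum_Iv_I+\zeta+\rho,\qquad v_I\in W_I,\qquad \|\rho\|_1\le kq4^BD_k^{4k}e^{-H}\le e^{-H/2}, \tag{C.1}
$$
where $\zeta$ is supported on $\Omega$.

Lemma 2(b) for comparable types, and (B.3) for incomparable types, give
$$
\|P_{W_I}P_{W_J}\|\le\frac1{\max(D_I,D_J)}\quad\text{if }I\ne J,
$$
$$
\|P_{W_I}P_{E_J}\|\le\frac1{\max(D_I,D_J)}\quad\text{unless }J\subsetneq I .
$$
Let $v\in W_I$. If $J\subsetneq I$, then $\|v1_{S_J}\|_1\le|S_J|\,\|v\|_\infty\le D_I^{1/5000-1/4}\|v\|$. Otherwise $\|v1_{S_J}\|_1\le\sqrt{D_J}\,\|P_{E_J}v\|\le D_I^{-1/2}\|v\|$. Summing over $J$ gives
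$$
\|v1_\Omega\|\le\|v1_\Omega\|_1\le D_I^{-1/5}\|v\|,\qquad v\in W_I. \tag{C.2}
$$

Suppose $\xi$ satisfies (4.1). Put $\bar\theta=\theta1_{\Omega^c}$ and
$$
\Lambda=\max_ID_I^{1/8}\|v_I\| .
$$
Since $\bar\theta$ is a nonzero integer vector, (C.1) gives $\Lambda\ge2^{-k-1}$. Let $I$ attain the maximum, and write $v=v_I$ and $D=D_I$. Then $\|v\|=\Lambda D^{-1/8}$, and every $v_J$ has norm at most $\Lambda$. Hence
$$
\begin{aligned}
\langle\bar\theta,v\rangle&=\sum_J\langle v_J,v-v1_\Omega\rangle+\langle\rho,v1_{\Omega^c}\rangle\\
&\ge\|v\|\big(\|v\|-2^k\Lambda D^{-1}-2^k\Lambda D^{-1/5}-e^{-H/2}\big)\ \ge\ \tfrac12\|v\|^2 .
\end{aligned}
$$
Since $\|v\|_\infty\le D^{-1/4}\|v\|$, it follows that
$$
\|\bar\theta\|_1\ge\tfrac12D^{1/4}\|v\|=\tfrac12D^{1/8}\Lambda\ge\tfrac12H^{12}\Lambda .
$$
Now (4.1), (C.1) and (C.2) yield
$$
\sum_J\langle\xi,v_J\rangle\ge\langle\xi,\bar\theta\rangle-\sum_J\|v_J1_\Omega\|_1-\|\rho\|_1\ge\big(\tfrac12H^9-2^k-1\big)\Lambda\ge2^k\Lambda .
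$$
Thus some $J$ has $\langle\xi,v_J\rangle\ge\Lambda\ge D_J^{1/8}\|v_J\|$, and this $v_J$ is nonzero. Therefore
$$
\|P_{W_J}\xi\|^2\ge D_J^{1/4}\ge H^2a_{|J|}\ge H^2\dim W_J .
$$
∎

**Proof of Theorem 1.** Put $\gamma=1/(2q)$. Consider one boosting iteration, conditionally on the current $\hat f$, and let
$$
V=\mathbb E\operatorname{Var}\big(f(x)\mid\hat f(x)\big)\le\|\hat f-f\|^2 .
$$
Conditioning on $x\in A$ changes the covariate distribution but not the regression function. Lemma 5 therefore applies on every level set $A$ with conditional variance at least $\alpha$. These level sets have total probability at least $V-\alpha$.

Let $V'$ be the mean conditional variance after splitting. Since $|h_A|\le1$, the Cauchy–Schwarz inequality gives
$$
V'\le V-\sum_A\mathbb P(A)\operatorname{Cov}(h_A,f\mid A)^2 .
$$
There are at most $q^2+1$ level sets. Those of probability below $4q^{-6}$ have total probability $O(q^{-4})$. By the Chernoff bound, each other level set receives $2q$ observations except with probability at most $e^{-q/2}$. Given the counts, the observations in a level set are independent draws from its conditional law. Lemma 5 and Jensen's inequality now give
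$$
\mathbb EV'\le V-\gamma^2(V-\alpha)+Cq^{-4}.
$$

There are $O(q^2)$ parts after splitting. Estimating their means from $q^7$ observations and rounding adds at most $C(q^{-5}+q^{-4})$ to the expected squared error. Since $Cq^{-4}\le\gamma^2\alpha$,
$$
\mathbb E\|\hat f_{\rm new}-f\|^2\le(1-\gamma^2)\|\hat f-f\|^2+2\gamma^2\alpha .
$$
After $q^3$ iterations the expected error is at most $e^{-q/4}+2\alpha\le3\alpha$.

Each run thus has error at most $6\alpha$ with probability at least $1/2$. With probability at least $1-\delta/2$, one of the runs has this accuracy. By Hoeffding's inequality, validation selects a fit with error at most $7\alpha$, except with a further probability $\delta/2$. Replacing $\alpha$ by $\alpha/7$ gives the stated accuracy.

The algorithm uses $O(q^{10}\log(2/\delta))$ observations. Since $q=D_{d+1}^2$, this is at most $N(\alpha)\log(2/\delta)$. Evaluating a fit requires at most $2q^3$ runs of the test, which gives the running time. ∎

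**Proof of Theorem 2.** The running time follows from Theorem 1. Call a block *pure* if it lies in one segment. By Theorem 1, with probability at least $1-\delta/4$ every pure block has a fit within $\nu/20$ of its regression function.

The covariates in $\mathcal B_i$ are independent of $\hat f_{i-1}$ and $\hat f_{i+1}$, and $N(\nu^2/400)\ge32\nu^{-4}$. By Hoeffding's inequality, with probability at least $1-\delta/4$ every statistic in (3.1) is within $\nu^2/8$ of $\|\hat f_{i+1}-\hat f_{i-1}\|^2$. Suppose both events hold.

Let $i_j$ be the block containing $t_j$. Its two neighbours are pure and belong to different segments, so their fits are at distance at least $0.9\nu$. Hence $i_j$ is flagged. If $|i-i_j|\ge2$ for every $j$, then the neighbours of block $i$ lie in one segment. Their fits are at distance at most $\nu/10$, so $i$ is not flagged. By A3, the sets $\{i_j-1,i_j,i_j+1\}$ are separated from one another and from the ends of the sample. Thus $\hat m=m_0$, and the $j$th run begins at some $i\in\{i_j-1,i_j\}$. Blocks $i-1$ and $i+2$ lie in segments $j$ and $j+1$, respectively. This proves the bound on the $\tilde f_j$.

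For localization, fix $j$ and one of the two possible values of $i$. Condition only on $f_-=\hat f_{i-1}$ and $f_+=\hat f_{i+2}$, and suppose both are accurate to within $\nu/20$. They are independent of the search window. For $t\ge t_j$ in the window put
$$
Z_t=(y_t-f_-(x_t))^2-(y_t-f_+(x_t))^2 .
$$
These variables are independent, $|Z_t|\le1$, and
$$
\mathbb EZ_t=\|f_{j+1}-f_-\|^2-\|f_{j+1}-f_+\|^2\ge0.9\nu_j^2,\qquad \mathbb EZ_t^2\le4\|f_+-f_-\|^2\le5\nu_j^2 .
$$
Hence $\mathbb Ee^{-Z_t/10}\le1-0.09\nu_j^2+0.05\nu_j^2\le e^{-\nu_j^2/25}$.

If $\hat t_j=t_j+s$ with $s>0$, then $Z_{t_j}+\dots+Z_{t_j+s-1}\le0$. By the maximal inequality for nonnegative supermartingales, this happens for some $s\ge a$ with probability at most $e^{-a\nu_j^2/25}$. The same bound holds to the left of $t_j$.

Take $a=25\nu_j^{-2}\log(8m_0/\delta)$. Summing over both sides, both values of $i$ and all $j$ adds at most $\delta/2$ to the failure probability. ∎
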